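\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\End}{End}
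\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}

\title{Admissible subcategories of surfaces with a smooth anticanonical curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F08; Secondary 14J26, 14J60}
\keywords{Phantom category, semiorthogonal decomposition, anticanonical divisor, spherical twist, exceptional collection}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective complex surface with a smooth anticanonical divisor $D$. We prove that $\Db(X)$ contains no phantom or quasi-phantom subcategory, as conjectured by Borisov and Kemboi. If $X$ is rational and has no $(-2)$-curves, we prove more: in every semiorthogonal decomposition of $\Db(X)$, all components except possibly one are generated by exceptional collections. There is no bound on the Picard number, and $-K_X$ need not be nef.

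An admissible subcategory defines an autoequivalence of $\Db(D)$, together with a natural transformation from the identity to it. For a phantom we show that this transformation is invertible, so that the subcategory is supported away from $D$. In general we measure a subcategory by how far its autoequivalence moves the phase of a point. The whole category moves it by two. When the displacement is at most one, we construct an exceptional object inside the subcategory.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Which pieces can the derived category of a surface have?}
The derived category of a rational surface is generated by an exceptional collection \cite{Orl92}. Mutating such a collection and grouping its members produces many semiorthogonal decompositions. It is much harder to decide whether there are others, because additive invariants need not detect a component. A nonzero admissible subcategory is a \emph{phantom} if its Grothendieck group and Hochschild homology vanish. It is a \emph{quasi-phantom} if the first is finite and the second vanishes.

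Phantoms were first found on varieties of general type \cite{GO13,BBKS15}. Krah then constructed one on the blow-up of $\PP^2$ in ten general points \cite{Kra24}, and further rational examples have followed \cite{MXY26,HLSZ26}. In the other direction, Pirozhkov proved that every admissible subcategory of $\Db(\PP^2)$ is generated by an exceptional collection, and that del Pezzo surfaces have no phantoms \cite{Pir23}. This paper concerns the range between these results, where $-K_X$ has a smooth section but need not have any positivity.

\subsection{The conjecture of Borisov and Kemboi}
Borisov and Kemboi proved that a blow-up of $\PP^2$ in very general points of a smooth cubic has no phantoms, and proposed the following statement \cite{BK24}.

\begin{conjecture}[Borisov--Kemboi]\label{conj:BK}
A smooth projective surface with a smooth effective anticanonical divisor has no phantom subcategories.
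\end{conjecture}

In the two cases just mentioned every curve meets the anticanonical divisor. In general there may be infinitely many curves disjoint from it. For related restrictions on subcategories with small support, see \cite{KaO15,Pir25,Kri26}.

Call an admissible subcategory \emph{numerically trivial} if all its objects have zero Chern character in $H^*(X,\mathbb Q)$. Phantoms and quasi-phantoms are numerically trivial.

\begin{theorem}[No phantoms]\label{thm:A}
Let $X$ be a smooth projective complex surface with a smooth divisor $D\in|-K_X|$. Then every numerically trivial admissible subcategory of $\Db(X)$ is zero. In particular Conjecture~\ref{conj:BK} holds.
\end{theorem}

\begin{remark}
The theorem applies to the blow-up of $\PP^2$ in any finite set of points of a smooth cubic, including points infinitely near along the cubic. The divisor $D$ may be disconnected, as happens for surfaces ruled over an elliptic curve.
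\end{remark}

\subsection{The structure of semiorthogonal decompositions}
Our second result concerns all admissible subcategories. For $\cA\subset\Db(X)$ admissible and $y\in X$, let $A_y\in\cA$ be the image of $\cO_y$ under the right adjoint of the inclusion, and put
\[
\rho(\cA)=\rk A_y .
\]
This integer does not depend on $y$, and it can be computed from the Euler form.

\begin{theorem}[Structure of decompositions]\label{thm:B}
Let $X$ be a smooth projective rational surface with a smooth anticanonical curve and without $(-2)$-curves.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Every admissible subcategory $\cA\subset\Db(X)$ with $\rho(\cA)\ge0$ is generated by an exceptional collection of sheaves.
\item In every semiorthogonal decomposition of $\Db(X)$, all components except possibly one are generated by exceptional collections of sheaves.
\end{enumerate}
In particular, every admissible subcategory is generated by an exceptional collection or is the orthogonal of one.
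\end{theorem}

\begin{remark}\label{rem:B}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Our interest is in the range $K_X^2\le0$. Examples are the blow-up of $\PP^2$ in nine very general points, its blow-up in any larger number of very general points of a smooth cubic, and relatively minimal rational elliptic surfaces with a section and irreducible fibres.
\item The anticanonical curve cannot be dispensed with, since Krah's phantom has $\rho=0$.
\item The theorem stops short of a full classification. It reduces the classification to the question whether every exceptional collection extends to a full one. For del Pezzo surfaces that question was answered by Kuleshov and Orlov \cite{KuO94}. For $K_X^2\le0$ we answer it only in the cases of Corollary~\ref{cor:ext}.
\end{enumerate}
\end{remark}

\subsection{Consequences}
Let $N(X)$ denote the rank of the numerical Grothendieck group of $X$. The first corollary confirms, for our surfaces, the fullness and Noetherian conjectures of Kuznetsov \cite{Kuz14}.

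\begin{corollary}\label{cor:full}
Let $X$ be as in Theorem~\ref{thm:A}. Every exceptional collection of length $N(X)$ is full. Every chain of admissible subcategories of $\Db(X)$ has at most $N(X)$ strict inclusions.
\end{corollary}

\begin{corollary}\label{cor:ext}
Let $X$ be as in Theorem~\ref{thm:B}. Let $E_1,\dots,E_k$ be an exceptional collection with Gram matrix $G=(\chi(E_a,E_b))$ and vector of ranks $r$. The collection extends to a full exceptional collection in each of the following cases:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $r^{t}G^{-1}r\le0$;
\item it contains line bundles $E_a,E_b$ with $\chi(E_a,E_b)\ge2$.
\end{enumerate}
\end{corollary}

\subsection{Outline of the proof and the new ingredients}
The framework is that of Pirozhkov \cite{Pir23}, also used in \cite{BK24}. Let $j\colon D\to X$ be the inclusion. By a theorem of Addington \cite{Add16}, an admissible subcategory $\cA$ defines an autoequivalence $T_\cA$ of $\Db(D)$ and a natural transformation $\eta\colon\id\to T_\cA$. For $x\in D$ there is a triangle
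\[
j^*A_x\longrightarrow\cO_x\xrightarrow{\ \eta_x\ }T_\cA(\cO_x).
\]
The last term is a shifted stable sheaf on a curve of genus one, which leaves few possibilities for $j^*A_x$. We add three ingredients.
\begin{enumerate}[label=(\roman*)]
\item \emph{Naturality of $\eta$.} If $\cA$ is numerically trivial, $\eta_x$ is invertible for very general $x$. Naturality carries this to line bundles, and hence to all of $\Db(D)$. This replaces any analysis of the curves in the support of $\cA$.
\item \emph{The phase of a subcategory.} Let $\psi(\cA)$ be the phase of $T_\cA(\cO_x)$. It lies in $[1,3]$, and at most one component of a decomposition has $\psi>2$. If $\psi(\cA)<2$, the projection of a suitable sheaf has no positive self-extensions. If $\psi(\cA)=2$, the projections of points define a conic bundle, and $\cA$ contains a line bundle.
\item \emph{Splitting without stability.} Objects without positive self-extensions are sums of shifted exceptional sheaves. For sheaves on del Pezzo surfaces this is proved in \cite{KuO94} using stability with respect to $-K_X$. Our argument uses only restriction to $D$.
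\end{enumerate}

\subsection{Organization}
Section~\ref{sec:prelim} recalls the results we use. Section~\ref{sec:phantom} proves Theorem~\ref{thm:A}. Sections~\ref{sec:phase}, \ref{sec:rigid} and~\ref{sec:small} introduce the phase, prove the splitting statement and construct exceptional objects. Section~\ref{sec:main} proves Theorem~\ref{thm:B}. Table~\ref{tab} records where each hypothesis is needed.

\begin{table}[ht]
\centering\small
\begin{tabular}{lll}
\toprule
Result & Hypotheses besides a smooth $D\in|-K_X|$ & Proof\\
\midrule
Theorem~\ref{thm:A}, Corollary~\ref{cor:full} & none & Section~\ref{sec:phantom}\\
Proposition~\ref{prop:phase} & $X$ rational & Section~\ref{sec:phase}\\
Theorem~\ref{thm:B}, Corollary~\ref{cor:ext} & $X$ rational, no $(-2)$-curves & Sections~\ref{sec:rigid}--\ref{sec:main}\\
\bottomrule
\end{tabular}
\caption{The results and their hypotheses.}\label{tab}
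\end{table}

\subsection*{Conventions}
The ground field is $\CC$ and surfaces are connected. Functors are derived unless stated otherwise. In a decomposition $\langle\cA,\cB\rangle$ there are no morphisms from $\cB$ to $\cA$. We write $\omega=\omega_X$, $\Hom^\bullet=\bigoplus_k\Ext^k[-k]$ and $\ext^k=\dim\Ext^k$. A $(-2)$-curve is a smooth rational curve of self-intersection $-2$.

\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is a smooth projective surface and $j\colon D\to X$ is a smooth anticanonical divisor. By adjunction, the components of $D$ have genus one.

\subsection{Projections}
Let $\cA\subset\Db(X)$ be admissible, and let $P=P_\cA$ be the inclusion composed with its right adjoint. Thus
\begin{equation}\label{eq:adj}
\Hom^\bullet(a,PG)\simeq\Hom^\bullet(a,G)\qquad(a\in\cA,\ G\in\Db(X)),
\end{equation}
and the cone of $PG\to G$ lies in $\cA^\perp$. The functor $P$ has a kernel $\cP\in\Db(X\times X)$ \cite{Kuz11}, and $A_y=P\cO_y$ is the restriction of $\cP$ to $\{y\}\times X$. We write $\Supp\cA$ for the union of the supports of the objects of $\cA$. By \eqref{eq:adj}, $y\in\Supp\cA$ if and only if $A_y\ne0$. The next lemma is standard; compare \cite{KaO15}.

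\begin{lemma}\label{lem:support}
\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $y$ is an isolated point of the support of an object of $\cA$, then $\cO_y\in\cA$.
\item If $\Supp\cA\cap D=\emptyset$, then $\cA=0$ or $\cA=\Db(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The object has a nonzero direct summand $a\in\cA$ supported at $y$. If $y\in\Supp b$, then $a^\vee\otimes b$ is a nonzero complex supported at $y$, so $\Hom^\bullet(a,b)\ne0$. Hence no $b\in\cA^\perp$ has $y$ in its support, and $\cO_y\in{}^\perp(\cA^\perp)=\cA$.

(2) Every $a\in\cA$ satisfies $a\otimes\omega\simeq a$, so $\cA^\perp={}^\perp\cA$ by Serre duality. The derived category of a connected variety has no nontrivial orthogonal decomposition \cite{Bri99}.
\end{proof}

\subsection{Complexes on a surface}
Let $M\in\Db(X)$ have cohomology sheaves $\cH^k$. The spectral sequence with $E_2^{p,q}=\bigoplus_k\Ext^p(\cH^k,\cH^{k+q})$ converges to $\Ext^{p+q}(M,M)$, and its column $p=1$ survives. Hence
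\begin{equation}\label{eq:ext1}
\textstyle\sum_k\ext^1(\cH^k,\cH^k)\le\ext^1(M,M).
\end{equation}
Since $\cO_D$ has a two-term locally free resolution, there are injections
\begin{equation}\label{eq:restrict}
\cH^k/I_D\cH^k\hookrightarrow\cH^k(j^*M).
\end{equation}
We also use Mukai's lemma \cite{Muk87,KuO94}. If $0\to Z\to M\to Q\to0$ is an exact sequence of sheaves with $\Hom(Z,Q)=\Ext^2(Q,Z)=0$, then
\begin{equation}\label{eq:mukai}
\ext^1(Z,Z)+\ext^1(Q,Q)\le\ext^1(M,M).
\end{equation}
Near a point of a smooth variety, a perfect complex is represented by a \emph{minimal complex} of free modules. Its ranks are the dimensions of the cohomology of the derived fibre at that point.

\subsection{Curves of genus one}\label{ss:elliptic}
Let $C$ be a smooth connected projective curve of genus one. We use the following facts \cite{Ati57,BuK06}. Every indecomposable object of $\Db(C)$ is a shifted semistable sheaf. The objects with $\End=\CC$ are the shifts of stable vector bundles and of skyscraper sheaves; we call them \emph{stable}. The semistable sheaves of a given slope form an abelian category equivalent to the category of torsion sheaves. Consequently an indecomposable sheaf $N$ satisfies, for some $m\ge1$,
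\begin{equation}\label{eq:tube}
\End(N)=\CC[t]/(t^m),\qquad\ker t^a=t^{m-a}N\quad(0\le a\le m).
\end{equation}

Each stable object has a phase $\phi$ for the central charge $-\deg+i\rk$. Vector bundles have phases in $(0,1)$, skyscraper sheaves have phase $1$, and $\phi(V[1])=\phi(V)+1$. By \cite[Theorem~9.1]{Bri07}, every autoequivalence $T$ determines an increasing homeomorphism $f_T$ of $\mathbb R$ such that $f_T(u+1)=f_T(u)+1$ and $\phi(TV)=f_T(\phi(V))$ for all stable $V$.

\subsection{The twist of an admissible subcategory}
Define the \emph{twist} $T_\cA$ by the triangle of Fourier--Mukai functors
\begin{equation}\label{eq:twist}
j^*P_\cA j_*\longrightarrow\id\xrightarrow{\ \eta\ }T_\cA
\end{equation}
on $\Db(D)$, in which the first arrow is the counit. We abbreviate $\eta_{\cO_x}$ to $\eta_x$.

\begin{proposition}[{\cite{Add16,HLS16}; see also \cite[Appendix~A]{KP21}}]\label{prop:twist}
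The functor $T_\cA$ is an autoequivalence, and $T_{\Db(X)}\simeq(-)\otimes\cO_D(-D)[2]$. If $\cA=\langle\cA_1,\cA_2\rangle$, then $T_\cA\simeq T_{\cA_1}\circ T_{\cA_2}$.
\end{proposition}

\section{Numerically trivial subcategories}\label{sec:phantom}

If $D=0$, Theorem~\ref{thm:A} follows from Lemma~\ref{lem:support}(2). We assume from now on that $D\ne0$.

\subsection{Ordinary points}

\begin{definition}
A point $x\in D$ is \emph{ordinary} if there is no curve $C\subset X$ with $C\cap D=\{x\}$ as sets.
\end{definition}

Thus, if a closed subset of $X$ meets $D$ exactly in an ordinary point, that point is isolated in it. As in \cite{BK24}, we control such curves by restricting their classes to $D$.

\begin{lemma}\label{lem:ordinary}
All but countably many points of $D$ are ordinary.
\end{lemma}

\begin{proof}
If $C\cap D=\{x\}$, then $\cO_X(C)|_D\simeq\cO_D(mx)$ with $m>0$, and a given line bundle has this form for only finitely many $x$. So it suffices to show that only countably many line bundles $\cO_X(C)$ occur. This is clear if $q(X)=0$.

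Let $q(X)>0$. Since $-K_X$ is effective and nonzero, the Albanese map of $X$ is a ruling over a curve of genus $q(X)$, and $D$ has degree two on its fibres. The components of $D$ have genus one, so none lies in a fibre. Hence $q(X)=1$ and $H^1(\cO_X)\to H^1(\cO_D)$ is injective. The sequence $0\to\omega\to\cO_X\to\cO_D\to0$ then gives $h^0(\cO_D)=1+h^1(\omega)=2$. So $D=D_1\sqcup D_2$ is a union of two sections. If $x\in D_1$, then $\cO_X(C)|_{D_2}$ is trivial. The restriction $\Pic^0(X)\to\Pic^0(D_2)$ is injective, so only countably many line bundles have this property. The case $x\in D_2$ is symmetric.
\end{proof}

\subsection{Projections of points and of line bundles}

\begin{lemma}\label{lem:point}
Let $x$ be ordinary, and assume that $\eta_x=0$. Suppose that $T_\cA(\cO_x)$ is either $\cO_{x'}[k]$ with $k\ne1$, or $W[k]$ with $W$ a vector bundle and $k\le0$. Then $\cO_x\in\cA$ and $T_\cA(\cO_x)\simeq\cO_x[2]$.
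\end{lemma}

\begin{proof}
By \eqref{eq:twist}, $j^*A_x\simeq\cO_x\oplus T_\cA(\cO_x)[-1]$. If $T_\cA(\cO_x)$ is a shift of $\cO_x$, the support of $A_x$ meets $D$ exactly in $x$. Then $\cO_x\in\cA$ by Lemma~\ref{lem:support}(1), so $A_x=\cO_x$ and $T_\cA(\cO_x)\simeq\cO_x[2]$.

We exclude the other cases. In each of them $\cH^0(j^*A_x)=\cO_x$. The minimal complex of $A_x$ at $x$ begins with $\cO\xrightarrow{g}\cO$ in degrees $-1$ and $0$, and any further term lies in positive degree. The function $g$ vanishes at $x$, and it is nonzero because $\cH^{-1}(j^*A_x)$ vanishes at $x$. The next differential is killed by $g$, so it is zero. Thus $\cH^0(A_x)\simeq\cO/(g)$ near $x$, and the support of $\cH^0(A_x)$ contains a curve through $x$. By \eqref{eq:restrict} this support meets $D$ only in $x$. This is impossible, since $x$ is ordinary.
\end{proof}

\begin{lemma}\label{lem:line}
\leavevmode
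\begin{enumerate}[label=\textup{(\arabic*)}]
\item For $V\in\Db(D)$, the morphism $\eta_V$ is invertible if and only if $Pj_*V=0$.
\item If $\eta_x$ is invertible, then $\eta_V\ne0$ for every line bundle $V$ on the component of $D$ containing $x$.
\item If $\eta_V$ is invertible for all line bundles $V$ on all components of $D$, then $\cA=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq:twist} and the following case of \eqref{eq:adj}:
\begin{equation}\label{eq:End}
\Hom^\bullet(Pj_*V,Pj_*V)\simeq\Hom^\bullet_D(j^*Pj_*V,V).
\end{equation}
For (2), choose a nonzero map $e\colon V\to\cO_x$. By naturality, $T_\cA(e)\circ\eta_V=\eta_x\circ e\ne0$. For (3), part (1) and \eqref{eq:adj} give $\Hom^\bullet(j^*a,V)=0$ for all $a\in\cA$ and all such $V$. Hence $j^*a=0$, and $\Supp\cA$ is disjoint from $D$. Since $D\ne0$, Lemma~\ref{lem:support}(2) gives $\cA=0$.
\end{proof}

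\subsection{Proofs of Theorem~\ref{thm:A} and Corollary~\ref{cor:full}}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\cA$ be numerically trivial. By \eqref{eq:twist}, $T_\cA$ preserves the rank and the degree on each component of $D$. Being an equivalence, it takes stable objects to stable objects.

Let $x$ be ordinary. Then $T_\cA(\cO_x)\simeq\cO_{x'}[2k]$ for some $x'$ and $k$, so $\eta_x$ is zero or invertible. If it were zero, Lemma~\ref{lem:point} would give $\cO_x\in\cA$, but $\cO_x$ has nonzero Chern character. So $\eta_x$ is invertible. By Lemma~\ref{lem:ordinary}, each component of $D$ contains such a point.

Let $V$ be a line bundle on a component of $D$. Then $T_\cA(V)\simeq V'[2l]$ for a line bundle $V'$ of the same degree on that component. By Lemma~\ref{lem:line}(2), $\eta_V\ne0$, so $l=0$. A nonzero map between line bundles of equal degree is invertible. Lemma~\ref{lem:line}(3) now gives $\cA=0$.
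\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:full}]
The projection functors of a semiorthogonal decomposition have kernels, so they act on cohomology. They split the $N(X)$-dimensional span of Chern characters into the direct sum of the spans of the components. By Theorem~\ref{thm:A} each nonzero component contributes a nonzero summand. Hence a decomposition has at most $N(X)$ nonzero components, which gives both statements.
\end{proof}

\section{The phase of an admissible subcategory}\label{sec:phase}

From now on $X$ is rational. Then $h^1(\omega)=0$, so $D$ is connected. Write $f_\cA=f_{T_\cA}$.

\begin{definition}
The \emph{phase} of $\cA$ is $\psi(\cA)=f_\cA(1)$. It is the phase of $T_\cA(\cO_x)$ for any $x\in D$.
\end{definition}

By Proposition~\ref{prop:twist}, $f_{\langle\cA_1,\cA_2\rangle}=f_{\cA_1}\circ f_{\cA_2}$ and $\psi(\Db(X))=3$.

\begin{proposition}\label{prop:phase}
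\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $\cA'\subset\cA$ are admissible, then $1\le\psi(\cA')\le\psi(\cA)\le3$.
\item If $\psi(\cA)=1$ and $x$ is ordinary, then $\eta_x$ is invertible and $x\notin\Supp\cA$.
\item We have $\rho(\cA)>0$ if $1<\psi(\cA)<2$, $\rho(\cA)<0$ if $2<\psi(\cA)<3$, and $\rho(\cA)=0$ otherwise.
\item At most one component of a semiorthogonal decomposition of $\Db(X)$ has phase greater than $2$.
\item Let $\Db(X)=\langle\cA,\cB\rangle$. If $\psi(\cB)\ge2$, then $\psi(\cA)\le2$. Moreover $\psi(\cB)=1$ if and only if $\psi(\cA)=3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\psi(\cA)\le1$ and let $x$ be ordinary. Then $T_\cA(\cO_x)$ is a stable sheaf shifted by some $k\le0$, and Lemma~\ref{lem:point} shows that $\eta_x\ne0$. This forces $T_\cA(\cO_x)\simeq\cO_x$, with $\eta_x$ invertible, and then $A_x=0$ by Lemma~\ref{lem:line}(1). This proves (2) and the bound $\psi\ge1$. Writing $\cA=\langle\cA',\cA''\rangle$, we get $\psi(\cA)=f_{\cA'}(\psi(\cA''))\ge\psi(\cA')$. Applied to $\cA\subset\Db(X)$, this also gives $\psi(\cA)\le3$, and (1) follows.

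Part (3) follows from $\rho(\cA)=\rk j^*A_x=-\rk T_\cA(\cO_x)$.

For (4), let $\Db(X)=\langle\cA_1,\dots,\cA_n\rangle$, so that $f_{\cA_1}\circ\dots\circ f_{\cA_n}(1)=3$. By (1), each factor preserves $[l,\infty)$ and $(l,\infty)$ for every integer $l$. A factor with $\psi>2$ maps $[l,\infty)$ into $(l+1,\infty)$. Two such factors would make the value greater than $3$.

Finally, (5) follows from $f_\cA(\psi(\cB))=3$ and $f_\cA(2)=\psi(\cA)+1$.
\end{proof}

\section{Objects without positive self-extensions}\label{sec:rigid}

For the rest of the paper $X$ is as in Theorem~\ref{thm:B}.

\subsection{Interior sheaves}
An integral curve $C\ne D$ satisfies
\begin{equation}\label{eq:adjunction}
C^2=2p_a(C)-2+C\cdot D .
\end{equation}
Since there are no $(-2)$-curves, every negative curve other than $D$ is a $(-1)$-curve. For the same reason, every curve disjoint from $D$ is nef.

Call a sheaf \emph{interior} if its support is disjoint from $D$. Interior sheaves $Z,Z'$ satisfy
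\begin{equation}\label{eq:interior}
Z\otimes\omega\simeq Z,\qquad\chi(Z',Z)=-c_1(Z')\cdot c_1(Z)\le0.
\end{equation}
By Serre duality, a nonzero interior sheaf therefore has
\begin{equation}\label{eq:interior2}
\ext^1(Z,Z)=2\dim\End(Z)-\chi(Z,Z)\ge2.
\end{equation}

\subsection{The splitting statement}

\begin{proposition}\label{prop:split}
Let $M\in\Db(X)$ be indecomposable, with $\Ext^k(M,M)=0$ for all $k>0$. Then $M$ is a shift of an exceptional sheaf, and $j^*M$ is stable.
\end{proposition}

\begin{proof}
\emph{Step 1: $M$ is a shifted sheaf.} By Serre duality, $\Ext^k(M,M\otimes\omega)=0$ for $k\le1$. The triangle $M\otimes\omega\to M\to j_*j^*M$ gives
\[
\Ext^k(M,M)\simeq\Ext^k_D(j^*M,j^*M)\qquad(k\le0).
\]
So $j^*M$ has a local endomorphism ring, and after a shift it is an indecomposable sheaf $N$. It follows that $\Ext^k(M,M)=0$ for $k\ne0$, and that $\End(M)=\CC[t]/(t^m)$ as in \eqref{eq:tube}. For $k\ne0$ the sheaf $\cH^k(M)$ is interior by \eqref{eq:restrict}, so it vanishes by \eqref{eq:ext1} and \eqref{eq:interior2}. Thus $M$ is a sheaf, and $0\to M\otimes\omega\to M\to N\to0$ is exact. It remains to show that $m=1$.

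\emph{Step 2: $M$ has no nonzero interior subsheaf.} Let $Z\subset M$ be the largest interior subsheaf and put $Q=M/Z$. Then $\Hom(Z,Q)=0$, and $\Ext^2(Q,Z)=\Hom(Z,Q\otimes\omega)^\vee=0$. By \eqref{eq:mukai} and \eqref{eq:interior2}, $Z=0$.

\emph{Step 3: the filtration by kernels.} Assume that $m\ge2$, and put $M_a=\ker t^a\subset M$. Consider the periodic complex with terms $M$ and differentials $t^a$ and $t^{m-a}$. Its restriction to $D$ is exact by \eqref{eq:tube}. So the equation of $D$ acts bijectively on its cohomology sheaves, and $M_a/t^{m-a}M$ is interior by Nakayama's lemma. Put
\[
I=t^{m-1}M,\qquad Z=M_1/I .
\]
For $1\le a\le m$, the map $t^{a-1}$ identifies $M_a/M_{a-1}$ with a subsheaf of $M_1$ containing $I$. Hence there are subsheaves $Z_a$ of the interior sheaf $Z$ such that
\begin{equation}\label{eq:class}
\textstyle[M]=m[I]+\sum_a[Z_a]\quad\text{in }K_0(X).
\end{equation}

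\emph{Step 4: $\Hom^\bullet(M,Z)=0$.} Since $M_{m-1}/tM$ is interior, Step~2 gives injections
\[
\Hom(M_{m-1},M\otimes\omega)\hookrightarrow\Hom(tM,M\otimes\omega)\hookrightarrow\Hom(M,M\otimes\omega)=0 .
\]
So $\Ext^2(M,M_{m-1})=0$, and the sequence $0\to M_{m-1}\to M\to I\to0$ shows that $\Ext^1(M,I)=\Ext^2(M,I)=0$.

A map $M\to tM$ is a noninvertible endomorphism of $M$, hence a multiple of $t$. So the sequence $0\to M_1\to M\to tM\to0$ gives $\Ext^1(M,M_1)=0$. Moreover $\Hom(M,I)$ and $\Hom(M,M_1)$ are both spanned by $t^{m-1}$. The sequence $0\to I\to M_1\to Z\to0$ now gives $\Hom(M,Z)=\Ext^1(M,Z)=0$. Finally, $\Ext^2(M,Z)=\Hom(Z,M\otimes\omega)^\vee=0$ by Step~2.

\emph{Step 5: conclusion.} By Step~4, \eqref{eq:class} and \eqref{eq:interior},
\[
\textstyle m\,\chi(I,Z)=-\sum_a\chi(Z_a,Z)\ge0 .
\]
We have $\Hom(I,Z)\subset\Hom(M,Z)=0$ and $\Ext^2(I,Z)=\Hom(Z,I\otimes\omega)^\vee=0$. Hence $\Ext^1(I,Z)=0$, and dually $\Ext^1(Z,I)=0$. So $Z$ is a direct summand of $M_1$, and $Z=0$ by Step~2. Then $[M]=m[I]$, and
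\[
m=\chi(M,M)=m^2\chi(I,I).
\]
This contradicts $m\ge2$.
\end{proof}

\section{Subcategories of phase at most two}\label{sec:small}

\begin{theorem}\label{thm:small}
Every nonzero admissible subcategory $\cA\subset\Db(X)$ with $\psi(\cA)\le2$ contains an exceptional sheaf.
\end{theorem}

Admissible subcategories are closed under direct summands. By Proposition~\ref{prop:split} it is therefore enough to find a nonzero object of $\cA$ without positive self-extensions. We fix an ordinary point $x$, write $T=T_\cA$, and distinguish three cases.

\subsection{Phase one}
Let $\psi(\cA)=1$, and let $V$ be a line bundle on $D$. Then $TV$ has phase in $(0,1)$, so it is a vector bundle. Its rank is $\chi(TV,T\cO_x)=\chi(V,\cO_x)=1$. By Proposition~\ref{prop:phase}(2) and Lemma~\ref{lem:line}(2), $\eta_V\colon V\to TV$ is nonzero. So $j^*Pj_*V\simeq N[-1]$ for a torsion sheaf $N$, and \eqref{eq:End} gives
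\[
\Hom^\bullet(Pj_*V,Pj_*V)\simeq\Hom_D^\bullet(N[-1],V).
\]
This is concentrated in degree zero. By Lemma~\ref{lem:line}(1) and~(3), $Pj_*V\ne0$ for some $V$.

\subsection{Phase between one and two}
Let $1<\psi(\cA)<2$. Then $T\cO_x\simeq W[1]$ for a vector bundle $W$ of rank $r>0$, and there is an exact sequence
\[
0\longrightarrow W\longrightarrow j^*A_x\longrightarrow\cO_x\longrightarrow0 .
\]
We have $\Hom^\bullet(A_y,A_y)\simeq\Hom^\bullet(A_y,\cO_y)$ for every $y\in X$. So it suffices to find $y$ such that $A_y$ is a vector bundle of rank $r$ near $y$. If the sequence does not split, then $j^*A_x$ is locally free and we take $y=x$.

Suppose that it splits. On a neighbourhood $U\subset X\times X$ of $(x,x)$, the kernel $\cP$ is then represented by a complex
\[
\cO_U\xrightarrow{\ c\ }\cO_U^{\oplus(r+1)}
\]
in degrees $-1$ and $0$. Let $Y\subset U$ be the zero scheme of $c$. Its ideal is the $r$-th Fitting ideal of the cokernel. If some point $(y,y)\in U$ lies outside $Y$, we are done. We assume that $Y$ contains the diagonal $\Delta\cap U$ and derive a contradiction.

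The closed set where $A_x$ is not a vector bundle in degree zero meets $D$ exactly in $x$, so $x$ is isolated in it. Thus $(x,x)$ is isolated in its fibre under the first projection $p\colon Y\to X$. Hence $Y$ has dimension at most two at $(x,x)$, and $\Delta\cap U$ is an irreducible component of $Y$. Over a dense open subset of $X$ it is disjoint from the other components. There it supports an open subscheme $Y'\subset Y$, which is finite and flat of some degree $\ell>0$ over that subset.

Let $y$ be a point of this subset. Since $c$ vanishes at $(y,y)$, the space $\Ext^1(A_y,A_y)\simeq\Ext^1(A_y,\cO_y)$ is one-dimensional. So the Kodaira--Spencer map of the family $\cP$ kills a nonzero tangent vector $v\colon\Spec\CC[\varepsilon]\to X$ at $y$. The first-order deformation of $A_y$ along $v$ is then trivial. Fitting ideals commute with base change, so the pullback of $Y'$ along $v$ is the constant subscheme $\Spec\CC[\varepsilon]\times Y'_y$.

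Let $u$ be a regular function near $y$. Its pullbacks to $Y'$ by the two projections differ by a nilpotent function. So the trace on $p_*\cO_{Y'}$ of the second pullback is $\ell u$. By the previous paragraph this trace is constant along $v$. Thus $v(u)=0$ for every $u$, which contradicts $v\ne0$.

\subsection{Phase two}
Let $\psi(\cA)=2$, so that $T\cO_x\simeq\cO_{x'}[1]$. We first construct a conic bundle.

\begin{lemma}\label{lem:conic}
There are a morphism $\pi\colon X\to\PP^1$, a smooth fibre $F\simeq\PP^1$ and an integer $k$ with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Every singular fibre of $\pi$ is a union of two $(-1)$-curves meeting transversally.
\item For every $a\in\cA$, the restriction $a|_F$ is a sum of shifts of $\cO_F(k)$.
\item The subcategory $\cA$ is stable under tensoring by $\cO_X(\pm F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
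The object $j^*A_x$ is a sheaf of length two with support $\{x,x'\}$. If $x'=x$, Lemma~\ref{lem:support}(1) gives $\cO_x\in\cA$ and $\psi(\cA)=3$. So $x'\ne x$, and \eqref{eq:End} gives
\[
\Hom^\bullet(A_x,A_x)\simeq\Hom_D^\bullet(\cO_x\oplus\cO_{x'},\cO_x)\simeq\CC\oplus\CC[-1].
\]
By \eqref{eq:restrict}, \eqref{eq:ext1} and \eqref{eq:interior2}, $A_x$ is a sheaf. It is simple, with one-dimensional support. It is pure, because a subsheaf $\cO_z$ would give a nonzero noninvertible endomorphism $A_x\to\cO_z\to A_x$.

The associated effective divisor $\Gamma$ satisfies $\Gamma\cdot D=2$ and $\Gamma^2=-\chi(A_x,A_x)=0$. Let $F$ be a component of $\Gamma$ through $x$. Since $x$ is ordinary, $F$ also contains $x'$. So $F\cdot D=2$ and $\Gamma=F+\Gamma'$, where $\Gamma'$ is disjoint from $D$ and hence nef. By \eqref{eq:adjunction}, $F^2=2p_a(F)\ge0$. Therefore $\Gamma^2=0$ forces $F^2=F\cdot\Gamma'=0$ and $F\simeq\PP^1$.

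Since $X$ is rational, $F$ is a fibre of a morphism $\pi\colon X\to\PP^1$. The components of singular fibres are rational curves of negative square, hence $(-1)$-curves. This gives (1). In particular every component of a fibre meets $D$, so $\Gamma'=0$ and $A_x\simeq\cO_F(k)$ for some $k$.

The counit $A_x\to\cO_x$ is nonzero, and its kernel $\cO_F(k-1)$ lies in $\cA^\perp$. So $\Hom^\bullet(a|_F,\cO_F(k-1))=0$ for all $a\in\cA$, which is (2). It follows that $a\otimes\cO_F\in\cA$. The triangles $a(-F)\to a\to a\otimes\cO_F$ and $a\to a(F)\to a\otimes\cO_F$ give (3).
\end{proof}

The next lemma completes the proof of Theorem~\ref{thm:small}, since line bundles on $X$ are exceptional.

\begin{lemma}
The subcategory $\cA$ contains a line bundle.
\end{lemma}

\begin{proof}
\emph{Step 1: a vector bundle.} Put $a=Pj_*\cO_D$. The phase of $T\cO_D$ lies in $(1,2)$, so $j^*a$ is an extension of $\cO_D$ by a vector bundle. Let $r>0$ be its rank. By Lemma~\ref{lem:conic}(3) and \eqref{eq:adj},
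\[
\Hom^\bullet(a(-nF),a)\simeq H^\bullet\bigl(D,(j^*a)^\vee(nF)\bigr).
\]
For $n\gg0$ this is concentrated in degree zero. Hence
\begin{equation}\label{eq:relative}
R^l\pi_*(a^\vee\otimes a)=0\qquad(l\ne0).
\end{equation}

Let $\Sigma$ be the closed set where $a$ is not a vector bundle in degree zero. It is disjoint from $D$. Since $F$ meets $D$, Lemma~\ref{lem:conic}(2) gives $a|_F\simeq\cO_F(k)^{\oplus r}$, so $\Sigma$ is also disjoint from $F$. Every curve meets $D\cup F$, so $\Sigma$ is finite.

Suppose that $\Sigma\ne\emptyset$, and let $w\ge1$ be the largest amplitude of a minimal complex of $a$ at a point of $\Sigma$. By Nakayama's lemma, $\cH^w(a^\vee\otimes a)$ is a nonzero sheaf of finite length. The fibres of $\pi$ are curves, so $R^w\pi_*(a^\vee\otimes a)$ surjects onto the direct image of this sheaf. This contradicts \eqref{eq:relative}. Thus $a$ is a vector bundle.

\emph{Step 2: a local summand of rank one.} Let $\Lambda=\pi_*\mathcal End(a)$. By \eqref{eq:relative} this is a locally free sheaf of algebras whose formation commutes with base change. Over a dense open set $B\subset\PP^1$ the fibres are smooth and $a$ restricts to $\cO(k)^{\oplus r}$. There $\Lambda$ is an Azumaya algebra of degree $r$. By Tsen's theorem, its generic fibre is a matrix algebra over $\CC(\PP^1)$.

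Let $z\notin B$. A vector bundle on a chain of projective lines is a sum of line bundles \cite{MT16}. So $\Lambda\otimes\CC(z)=\End(a|_{\pi^{-1}(z)})$ contains an idempotent of rank one. Lift it to an idempotent $e_z$ of the completion $\widehat\Lambda_z$. Then $e_z\widehat\Lambda_z$ is a lattice in the simple right module over the completed generic fibre of $\Lambda$.

Lattices may be prescribed at finitely many points. Hence there is a right $\Lambda$-module $N$, locally free of rank $r$ over $\cO_{\PP^1}$, with $\widehat N_z\simeq e_z\widehat\Lambda_z$ for all $z\notin B$. It is locally projective over $\Lambda$: at these points by construction, and over $B$ because $\Lambda$ is Azumaya there. Put
\[
L=\pi^*N\otimes_{\pi^*\Lambda}a .
\]
Locally over $\PP^1$, the sheaf $L$ is a direct summand of a sum of copies of $a$. It has rank one, so it is a line bundle.

Let $b\in{}^\perp\cA$. Lemma~\ref{lem:conic}(3) gives $\Hom^\bullet(b,a(nF))=0$ for all $n$, so $\pi_*(b^\vee\otimes a)=0$. Hence $\pi_*(b^\vee\otimes L)=0$, and $\Hom^\bullet(b,L)=0$. Thus $L\in({}^\perp\cA)^\perp=\cA$.
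\end{proof}

\section{The structure theorem and its consequences}\label{sec:main}

\begin{theorem}\label{thm:general}
If $\psi(\cA)\le2$ or $\psi(\cA)=3$, then $\cA$ is generated by an exceptional collection of sheaves.
\end{theorem}

\begin{proof}
Let $\psi(\cA)\le2$ and $\cA\ne0$. By Theorem~\ref{thm:small}, $\cA=\langle\cA',E\rangle$ for an exceptional sheaf $E$. By Proposition~\ref{prop:phase}(1), $\psi(\cA')\le2$, so we may repeat the argument while $\cA'\ne0$. The process stops, because exceptional collections have length at most $N(X)$.

Let $\psi(\cA)=3$, and put $\cB={}^\perp\cA$. Then $\psi(\cB)=1$ by Proposition~\ref{prop:phase}(5), so $\cB$ is generated by an exceptional collection of sheaves. Let $E$ be a member. Its support does not contain $D$ by Proposition~\ref{prop:phase}(2), and $j^*E$ is stable by Proposition~\ref{prop:split}. So $j^*E$ is a skyscraper sheaf. As in Lemma~\ref{lem:conic}, the simple sheaf $E$ is pure of dimension one. Its divisor is $C+\Gamma'$, where $C$ is integral, $C\cdot D=1$, and $\Gamma'$ is disjoint from $D$, hence nef. We have
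\[
-1=-\chi(E,E)=C^2+2\,C\cdot\Gamma'+\Gamma'^2 ,
\]
and $C^2\ge-1$ by \eqref{eq:adjunction}. So $C$ is a $(-1)$-curve disjoint from $\Gamma'$. The support of $E$ is connected, so $\Gamma'=0$ and $E$ is a line bundle on $C$.

Thus $\cB$ is generated by an exceptional collection $\cO_{C_1}(k_1),\dots,\cO_{C_n}(k_n)$. The Euler pairing of two members is $-C_a\cdot C_b$, so the curves are pairwise disjoint. After tensoring by a line bundle we may assume that all $k_a=-1$. Let $X'$ be the surface obtained by contracting these curves. Orlov's blow-up formula \cite{Orl92} gives ${}^\perp\cB\simeq\Db(X')$, and $\cA=\cB^\perp={}^\perp\cB\otimes\omega$. The rational surface $X'$ has a full exceptional collection, and hence so does $\cA$. Its members are shifted sheaves by Proposition~\ref{prop:split}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If $\rho(\cA)\ge0$, then $\psi(\cA)\le2$ or $\psi(\cA)=3$ by Proposition~\ref{prop:phase}(1) and~(3). So (1) follows from Theorem~\ref{thm:general}. Part (2) follows from the same theorem and Proposition~\ref{prop:phase}(4). For the last assertion, apply (2) to $\Db(X)=\langle\cA,{}^\perp\cA\rangle$.
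\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ext}]
Let $\cA$ be generated by the collection, and write $[A_y]=\sum_bc_b[E_b]$. By \eqref{eq:adj}, $\chi(E_a,A_y)=\rk E_a$. So $Gc=r$ and $\rho(\cA)=r^tG^{-1}r$.

In case (a), Proposition~\ref{prop:phase}(3) gives $\psi(\cA)=1$ or $\psi(\cA)\ge2$. In case (b), the subcategory $\cA'=\langle E_a,E_b\rangle$ has $\rho(\cA')=2-\chi(E_a,E_b)\le0$ and has full support. Hence $\psi(\cA)\ge\psi(\cA')\ge2$ by Proposition~\ref{prop:phase}(1)--(3).

In both cases, Proposition~\ref{prop:phase}(5) applied to $\langle\cA^\perp,\cA\rangle$ shows that $\psi(\cA^\perp)=3$ or $\psi(\cA^\perp)\le2$. By Theorem~\ref{thm:general}, $\cA^\perp$ is generated by an exceptional collection.
\end{proof}

\end{document}
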